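\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\newtheorem{corol}[theorema]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[The codimension four theorem under collapse]
{Collapsing almost Ricci-flat manifolds and the codimension four theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Gromov--Hausdorff limits of complete $n$-manifolds with Ricci curvature tending to zero which split off $\R^{n-2}$. All of them are flat, with no assumption on volume, topology or sectional curvature. Consequently, no boundary appears when orientable manifolds with bounded Ricci curvature collapse by one dimension. Without collapse, Cheeger and Naber obtain flatness already from a factor $\R^{n-3}$. We show that under collapse such a factor permits codimension two singularities of every cone angle, even for Ricci-flat sequences, and that its complement can be any closed convex surface.
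\end{abstract}

\maketitle

Sequences of Riemannian manifolds whose Ricci tensor tends to zero describe the small-scale structure of Einstein manifolds and, more generally, of manifolds with bounded Ricci curvature. Shrinking flat tori and blow-downs of ALE spaces are the simplest examples. Others are the Ricci-flat K3 surfaces of Gross and Wilson \cite{GW}, which collapse to a $2$-sphere, and the $4$-manifolds of Anderson \cite{An2}, which collapse to a $3$-torus with unbounded curvature.

When the volume of a unit ball stays bounded below, the limits are governed by the codimension four theorem of Cheeger and Naber \cite{CN}: the singular set of a limit of $n$-manifolds has dimension at most $n-4$. In particular, if the Ricci tensor tends to zero and the limit splits off $\R^{n-3}$, then the limit is flat. It is natural to ask how much of this survives when the volume tends to zero.

The answers known to us need further hypotheses. Naber and Tian \cite{NT} show that a compact limit is a Ricci-flat orbifold if the sectional curvature is bounded. In dimension four, Cheeger and Tian \cite{CT} and Lott \cite{Lo} describe the limit when the Euler characteristic is bounded. Naber and Zhang \cite{NZ} prove an $\epsilon$-regularity theorem when the local fundamental group has maximal rank. With only a lower Ricci bound, a collapsed limit may have no manifold points \cite{HNW} and may have dense boundary \cite{Zh}, although limits of dimension two are always surfaces \cite{BD}.

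Here we assume nothing beyond the two-sided Ricci bound. All manifolds are connected, complete and without boundary.

\begin{definition}
A pointed metric space is an \emph{almost Ricci-flat limit of $n$-manifolds} if it is the pointed Gromov--Hausdorff limit of $n$-dimensional Riemannian manifolds $M_i$ with $\sup|\Ric_{M_i}|\to0$.
\end{definition}

Our main result is the following classification.

\begin{theorema}\label{1}
Let $n\geq3$ and let $\R^{n-2}\times Y$ be an almost Ricci-flat limit of $n$-manifolds $M_i$.
\begin{itemize}
\item[(i)] If the $M_i$ are orientable, then $Y$ is isometric to $\R^2/H$ for a closed group $H$ of translations. Thus $Y$ is a point, a line, a circle, a plane, a flat cylinder or a flat torus.
\item[(ii)] In general, $Y$ is one of these spaces or its quotient by an isometric involution.
\end{itemize}
\end{theorema}

\begin{remarks}
1. Every space in (i) occurs, with flat $M_i$. Thin flat M\"obius bands converge to a half-line, so orientability is needed in (i).

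2. The upper Ricci bound is essential. With the lower bound alone, $Y$ can be any nonnegatively curved surface, and it can be a half-line or an interval even for orientable $M_i$.

3. The theorem concerns the limit only. By Anderson's examples, the curvature of the $M_i$ need not be bounded.
\end{remarks}

Cheeger and Colding \cite{CC2} proved that noncollapsed limits have no boundary. With a two-sided bound this remains true after the loss of one dimension.

\begin{corol}\label{2}
Let $X$ be a pointed limit of orientable $n$-manifolds, $n\geq3$, with $|\Ric|\leq n-1$. Then no tangent cone of $X$ is the half-space $\R^{n-2}\times[0,\infty)$. In particular, no open subset of $X$ is an $(n-1)$-dimensional Riemannian manifold with nonempty boundary.
\end{corol}

There is also a consequence for closed manifolds.

\begin{corol}\label{3}
Let $M_i$ be closed orientable $n$-manifolds, $n\geq3$, with bounded diameter, $\sup|\Ric_{M_i}|\to0$ and $b_1(M_i)\geq n-2$. Then every limit of the $M_i$ is the quotient of a flat torus, possibly a point, by a finite group of isometries.
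\end{corol}

We turn to limits $\R^{n-3}\times Y$. These need not be flat, for a well-known reason: quotients of $\R^3$ by screw motions can collapse to a positively curved plane. In that example, however, the manifolds themselves are flat, and $Y$ is smooth and noncompact. One might still hope that a two-dimensional $Y$ is always an orbifold, and a flat one if it is compact. Both statements are false. Write $C_\beta$ for the flat two-dimensional cone of angle $2\pi\beta$.

\begin{theorema}\label{4}
For every $n\geq4$ and every $\beta\in(0,1)$, the space $\R^{n-3}\times C_\beta$ is a pointed limit of orientable Ricci-flat $n$-manifolds.
\end{theorema}

\begin{theorema}\label{5}
Let $n\geq4$ and let $Y$ be the boundary of a compact convex body in $\R^3$, with its intrinsic metric. Then $\R^{n-3}\times Y$ is an almost Ricci-flat limit of orientable $n$-manifolds. Moreover, $(\R/\Z)^{n-3}\times Y$ is an almost Ricci-flat limit of closed orientable $n$-manifolds with $b_1=n-3$.
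\end{theorema}

For instance, the product of a circle and a round $2$-sphere is a limit of closed $4$-manifolds whose Ricci tensor tends to zero. Hence the number $n-2$ is optimal both in Theorem \ref{1} and in Corollary \ref{3}. We do not classify the limits with a factor $\R^{n-3}$, and we do not know whether the metrics in Theorem \ref{5} can be made exactly Ricci-flat.
\bigskip

The proof of Theorem \ref{1} follows the scheme by which Cheeger and Naber exclude codimension two singularities. Their slicing theorem requires no lower volume bound. It gives a surface in $M_i$ along which the manifold almost splits off $\R^{n-2}$ at every point and at every scale. They blow up where the harmonic radius is smallest on this surface, but in a collapsed manifold the harmonic radius is small everywhere. We use instead the first scale at which one of two things happens: the manifold stops resembling a member of the compact family $\R^{n-2}\times\R^2/H$, or the surface stops filling the second factor. Because of the second condition, the surface reaches every point of the second factor in a blow-up limit. The first condition then prevents that factor from having an endpoint. This occupies sections \ref{factors}--\ref{blow}.

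The examples come from the periodic chains of Schwarzschild metrics found by Myers \cite{My} and by Korotkin and Nicolai \cite{KN}. In section \ref{chains} we show that a chain of small linear density $\sigma$ looks, from a distance of order $\beta^{-1/\sigma^2}$, like a conical line of angle $2\pi\beta$. The results stated above are deduced in section \ref{proofs}.

\section{The possible factors}\label{factors}

In sections \ref{factors}--\ref{blow} we put $k=n-2$. Let $\F$ be the family of spaces $\R^k\times\R^2/H$, where $H$ is a closed subgroup of $(\R^2,+)$. These spaces are homogeneous, so the base point is irrelevant, and $\F$ is invariant under rescaling. The closed subgroups of $\R^2$ form a compact space for local Hausdorff convergence, and convergence of subgroups implies pointed convergence of the quotients. Hence $\F$ is compact.

Let $B^+$ be the closed unit ball of $\R^k\times[0,\infty)$ about a boundary point. The members of $\F$ are manifolds without boundary, so none has a unit ball isometric to $B^+$ as a pointed space. By compactness we can fix $\eta>0$ such that
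\begin{equation}\label{eta}
d_{GH}(B^+,B)>\eta\quad\text{for every closed unit ball $B$ in a member of $\F$.}
\end{equation}
Here $d_{GH}$ denotes the Gromov--Hausdorff distance of pointed compact spaces.

Known results reduce Theorem \ref{1} to the exclusion of endpoints.

\begin{lemma}\label{list}
Let $\R^k\times Y$ be an almost Ricci-flat limit of orientable $n$-manifolds. Then $Y$ is of the form $\R^2/H$, or is a half-line, or is a compact interval of positive length.
\end{lemma}

\begin{proof}
Suppose first that a subsequence is noncollapsed. By \cite{CN}, the singular set of the limit has dimension at most $n-4$. It is invariant under the translations of $\R^k$, and so it is empty. By \cite{An1} and \cite[\S7]{CC2}, the limit is then a smooth Ricci-flat manifold and the convergence is $C^{1,\alpha}$ on compact sets. In particular the limit is orientable. Thus $Y$ is a complete orientable flat surface, that is, a plane, a cylinder or a torus.

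If the sequence collapses, the limit has Hausdorff dimension at most $n-1$ \cite[\S3]{CC2}. Hence $Y$ has Hausdorff dimension at most $1$. By the splitting theorem \cite{Gi}, $Y$ carries a measure making it an $\mathrm{RCD}(0,2)$ space. Such a space of Hausdorff dimension less than $2$ is a point, a line, a circle, a half-line or an interval \cite{KL}.
\end{proof}

\section{Slices and their regularity scale}\label{slices}

Recall from \cite{CN} that a harmonic map $u:B(x,r)\to\R^k$ is \emph{$\epsilon$-splitting} if $|\nabla u|\leq1+\epsilon$ and the averages over $B(x,r)$ of
$$|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2\qquad\text{and}\qquad r^2|\nabla^2u^a|^2$$
are less than $\epsilon^2$. We shall use two results about such maps. Neither involves a lower bound on volume. The first is due to Cheeger and Colding \cite{CC1} (see also \cite[\S1]{CN}).

\begin{lemma}\label{split}
Let $(M_i,p_i)$ be $n$-manifolds with $\Ric\geq-\delta_i$, where $\delta_i\to0$.
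\begin{itemize}
\item[(i)] Suppose that $M_i\to\R^k\times Y$. Then for every $R$ there are $\epsilon_i$-splitting maps on $B(p_i,R)$, with $\epsilon_i\to0$, which converge to the projection onto $\R^k$.
\item[(ii)] Let $w_i$ be maps into $\R^k$ with $w_i(p_i)=0$. Suppose that, for all $R,\epsilon>0$, the map $w_i$ is $\epsilon$-splitting on $B(p_i,R)$ when $i$ is large. Then a subsequence of the $M_i$ converges to a product $\R^k\times Y$, and the $w_i$ converge to the projection onto $\R^k$.
\end{itemize}
\end{lemma}

The second is the slicing theorem of \cite{CN}. It is here that we need $k=n-2$.

\begin{theorem}[Cheeger--Naber]\label{slicing}
For every $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ with the following property. Let $\Ric_M\geq-\delta$ and let $u:B(p,2)\to\R^{n-2}$ be $\delta$-splitting, with $u(p)=0$. Then, for all $s$ in the unit ball of $\R^{n-2}$ outside a set of measure less than $\epsilon$:
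\begin{itemize}
\item[(i)] the set $u^{-1}(s)\cap B(p,1)$ is nonempty;
\item[(ii)] for every $x$ in this set and every $r\leq1/2$, there is $A\in GL(n-2,\R)$ such that $Au$ is $\epsilon$-splitting on $B(x,r)$.
\end{itemize}
\end{theorem}

The matrices attached to comparable balls agree up to an almost orthogonal factor.

\begin{lemma}\label{compare}
Let $B(x,r)\subset B(y,R)$, where $r\leq R\leq\Lambda r$ and $R^2\Ric\geq-1$. Suppose that $Au$ is $\epsilon$-splitting on $B(x,r)$ and $A'u$ is $\epsilon$-splitting on $B(y,R)$. If $\epsilon\leq\epsilon(n,\Lambda)$, then $T=A(A')^{-1}$ satisfies $|TT^t-I|\leq C(n,\Lambda)\epsilon$.
\end{lemma}

\begin{proof}
Let $G$ be the average over $B(x,r)$ of the Gram matrix of $\nabla(A'u)$. Volume comparison gives $|G-I|\leq C\epsilon$. The corresponding average for $Au$ is $TGT^t$, which is also within $C\epsilon$ of $I$.
\end{proof}

For the rest of this section and in the next, we fix orientable $n$-manifolds $(M_i,p_i)$ with $\sup|\Ric|\to0$ whose limit splits off $\R^k$.

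\begin{proposition}\label{F}
For large $i$ there are numbers $R_i\to\infty$ and $\epsilon_i\to0$, with $R_i^2\sup|\Ric_{M_i}|\to0$, and harmonic maps $u_i:B(p_i,2R_i)\to\R^k$ such that:
\begin{itemize}
\item[(i)] $0$ is a regular value of $u_i$, and $F_i=u_i^{-1}(0)\cap B(p_i,R_i)$ meets $B(p_i,1)$;
\item[(ii)] for every $x\in F_i$ and $r\leq R_i/2$, there is an invertible matrix $A$ such that $v_{x,r}=Au_i$ is $\epsilon_i$-splitting on $B(x,r)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $R\geq1$, and take $\epsilon$ so small that $\epsilon(R^k+1)$ is less than the volume of the unit ball of $\R^k$. Lemma \ref{split}(i) gives maps $u$ on $B(p_i,2R)$, with $u(p_i)=0$, whose splitting error tends to zero. By volume comparison, their error on $B(p_i,2)$ also tends to zero.

Apply Theorem \ref{slicing}(ii) at scale $R$ and Theorem \ref{slicing}(i) at scale $1$. For large $i$, the two exceptional sets have total measure less than $\epsilon(R^k+1)$. By Sard's theorem some regular value $s$ in the unit ball avoids both, and we put $u_i=u-s$. A diagonal argument, with $R\to\infty$ and $\epsilon\to0$ sufficiently slowly, completes the proof.
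\end{proof}

We fix one choice of $v_{x,r}$ for each pair $(x,r)$.

\begin{definition}
Let $x\in F_i$ and $0<r\leq R_i/2$. The pair $(x,r)$ is \emph{regular} if:
\begin{itemize}
\item[(a)] the closed ball of radius $r$ about $x$, rescaled to radius $1$, is at distance $d_{GH}\leq\eta$ from the closed unit ball of some member of $\F$;
\item[(b)] every $z\in B(x,r)$ with $|v_{x,r}(z)|\leq r/10$ satisfies $d(z,F_i)\leq r/4$.
\end{itemize}
The \emph{regularity scale} $\ell(x)$ is the supremum of those $t\in[0,R_i/2]$ for which $(x,r)$ is regular whenever $0<r<t$.
\end{definition}

\begin{lemma}\label{positive}
For each sufficiently large $i$, the function $\ell$ has a positive lower bound on $F_i\cap B(p_i,R_i/2)$.
\end{lemma}

\begin{proof}
Otherwise, with $i$ fixed, there are pairs $(x_j,r_j)$ which are not regular, with $r_j\to0$ and $x_j\to x\in F_i$. After rescaling by $r_j^{-1}$ about $x_j$, the manifold converges smoothly to $T_xM\cong\R^n\in\F$. So (a) holds for large $j$.

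Since $du_i$ is surjective at $x$, the rescaled surfaces $F_i$ converge to $\ker (du_i)_x$. For the same reason the matrices defining $v_{x_j,r_j}$ are bounded. Along a subsequence, the maps $r_j^{-1}v_{x_j,r_j}$ therefore converge to a linear map $\lambda$ with the same kernel and with $|\lambda\lambda^t-I|\leq C\epsilon_i$. If $\epsilon_i$ is small, then $|\lambda(z)|\leq1/10$ implies $d(z,\ker\lambda)\leq1/5$. Hence (b) also holds for large $j$, a contradiction.
\end{proof}

\section{Blowing up along a slice}\label{blow}

The next lemma says that a lower bound for $\ell$ on a large part of the slice improves itself.

\begin{lemma}\label{improve}
Let $y_i\in F_i\cap B(p_i,R_i/2)$, and let $r_i>0$ satisfy $r_i/R_i\to0$. Suppose that for every $L$,
\begin{equation}\label{hyp}
\ell\geq r_i/4\quad\text{on }F_i\cap B(y_i,Lr_i)\quad\text{for all large }i.
\end{equation}
Then every subsequential limit of $(M_i,r_i^{-1}d,y_i)$ belongs to $\F$, and $\ell(y_i)\geq2r_i$ for all large $i$.
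\end{lemma}

\begin{proof}
We rescale the metrics and the maps so that $r_i=1$. The Ricci tensors still tend to zero, and now $R_i\to\infty$ in the new units. We may pass to subsequences freely.

Put $w_i=v_{y_i,1}$. For fixed $L\geq1$, Lemma \ref{compare} shows that $w_i$ and $v_{y_i,L}$ differ by a matrix which is asymptotically orthogonal. So the splitting error of $w_i$ on $B(y_i,L)$ tends to zero. By Lemma \ref{split}(ii), we may assume that $(M_i,y_i)$ converges to a product $\R^k\times Y$ and that $w_i$ converges to the projection $\pi$. Another application of Lemma \ref{compare} gives
\begin{equation}\label{norm}
|v_{x_i,t_i}|\to|\pi|\quad\text{locally uniformly,}
\end{equation}
whenever $x_i\in F_i$ stays at bounded distance from $y_i$ and $t_i\to t\in(0,\infty)$. We may also assume that $F_i$ converges, in the local Hausdorff sense, to a closed set $F$. This set contains the base point and lies in $\{0\}\times Y$.
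\smallskip

\noindent{\bf Claim 1.} $F=\{0\}\times Y$.

Suppose not. Since $Y$ is connected, there is a point $z\in\{0\}\times Y$ with $t=d(z,F)\in(0,1/10)$. Let $x\in F$ be a nearest point to $z$. Choose $x_i\in F_i$ and $z_i\in M_i$ converging to $x$ and $z$. For large $i$, the pair $(x_i,2t)$ is regular by \eqref{hyp}, and $z_i\in B(x_i,2t)$. By \eqref{norm}, $v_{x_i,2t}(z_i)\to0$. Condition (b) now gives $d(z_i,F_i)\leq t/2$. Hence $d(z,F)\leq t/2$, which is absurd.
\smallskip

\noindent{\bf Claim 2.} $\R^k\times Y$ belongs to $\F$.

By Lemma \ref{list}, the alternative is that $Y$ is a half-line or an interval. Let $q$ be an endpoint. By Claim 1 there are points $x_i\in F_i$ converging to $(0,q)$. Take $t>0$ smaller than $1/4$ and than the length of $Y$. The closed balls of radius $t$ about $x_i$, rescaled to radius $1$, converge to $B^+$. But $(x_i,t)$ is regular for large $i$, so condition (a) contradicts \eqref{eta}.
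\smallskip

\noindent{\bf Claim 3.} $\ell(y_i)\geq2$ for large $i$.

Otherwise there are $t_i\in[1/4,2]$, converging to some $t$, such that $(y_i,t_i)$ is not regular. By Claim 2 and the scale invariance of $\F$, these pairs satisfy (a) for large $i$. So they violate (b). Using \eqref{norm}, we obtain in the limit a point $z$ with $|\pi(z)|\leq t/10$ and $d(z,F)\geq t/4$. This is impossible, because $d(z,F)=|\pi(z)|$ by Claim 1.
\end{proof}

\begin{proposition}\label{uniform}
There is $m>0$ such that $\ell\geq mR_i$ on $F_i\cap B(p_i,R_i/4)$ for all large $i$.
\end{proposition}

\begin{proof}
On $F_i\cap B(p_i,R_i/2)$ put
$$D(x)=R_i/2-d(x,p_i),\qquad m_i=\inf\ell/D.$$
By Lemma \ref{positive}, $m_i>0$. It is enough to show that $\liminf m_i>0$.

Suppose that $m_i\to0$ along a subsequence. Choose $y_i$ with $\ell(y_i)<2m_iD(y_i)$, and put $r_i=\ell(y_i)$. Then $r_i/D(y_i)\to0$, and hence $r_i/R_i\to0$. If $x\in F_i$ and $d(x,y_i)<D(y_i)/2$, then
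$$\ell(x)\geq m_iD(x)\geq\tfrac12m_iD(y_i)>r_i/4.$$
Thus \eqref{hyp} holds. Lemma \ref{improve} gives $r_i=\ell(y_i)\geq2r_i$, a contradiction.
\end{proof}

\section{Periodic chains of Schwarzschild metrics}\label{chains}

Let $(\rho,z,\varphi)$ be cylindrical coordinates on $\R^3$, and let $U(\rho,z)$ be an axisymmetric harmonic function. The Weyl metric
\begin{equation}\label{weyl}
g=e^{2U}d\tau^2+e^{2\gamma-2U}(d\rho^2+dz^2)+e^{-2U}\rho^2d\varphi^2
\end{equation}
is Ricci-flat on $\{\rho>0\}$ provided that
\begin{equation}\label{gamma}
\gamma_\rho=\rho\,(U_\rho^2-U_z^2),\qquad\gamma_z=2\rho\,U_\rho U_z.
\end{equation}
A function of $\rho$ and $z$ is harmonic for $g$ if and only if it is harmonic on $\R^3$.

Let $0<\sigma<1/2$ and $J=[-\sigma/2,\sigma/2]$. The potential
$$U_0=-\frac12\int_J\frac{d\zeta}{\sqrt{\rho^2+(z-\zeta)^2}}$$
gives the Riemannian Schwarzschild metric of mass $\sigma/2$ on $\R^2\times S^2$. Here the solution $\gamma_0$ of \eqref{gamma} vanishes on the axis outside $J$, and $\tau$ has period $4\pi\sigma$. In the usual Schwarzschild coordinates $r\geq\sigma$ and $\vartheta$,
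$$\rho^2=r(r-\sigma)\sin^2\vartheta,\qquad z=(r-\sigma/2)\cos\vartheta.$$

The function
$$P(\rho,z)=\log\rho-2\sum_{l\geq1}K_0(2\pi l\rho)\cos2\pi lz,$$
where $K_0$ is the modified Bessel function, is harmonic on $\R^3$ away from the integer points of the axis. Near each of these points it differs from $-1/(2\operatorname{dist})$ by a smooth function. We take
$$U(\rho,z)=\int_JP(\rho,z-\zeta)\,d\zeta$$
and normalize $\gamma$ by $\gamma(0,1/2)=0$. Since $U$ is even about $z=0$ and about $z=1/2$, so is $\gamma$. Thus $\gamma$ has period $1$ in $z$, and it vanishes on the axis outside $J+\Z$.

This is the solution of \cite{My,KN}. In Riemannian signature, and with the period of $\tau$ given in \eqref{period} below, it extends smoothly over $\rho=0$ to a complete Ricci-flat $4$-manifold $M_\sigma$ (see \cite{KRWY}). Near each interval $J+j$ it is a distorted Schwarzschild metric in the sense of \cite{GH}, and $z$ is a smooth function on $M_\sigma$. The set $\{\rho=0\}$ is a chain of $2$-spheres. Its complement is orientable, and hence so is $M_\sigma$. The translation $z\mapsto z+1$ generates a free isometric $\Z$-action, which is cocompact on each set $\{\rho\leq c\}$.

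We need estimates which are uniform as $\sigma\to0$.

\begin{lemma}\label{estimates}
With constants independent of $\sigma$, the following hold.
\begin{itemize}
\item[(i)] There is a number $c_\sigma=O(\sigma^2)$ such that, for $\rho\geq1$,
$$U=\sigma\log\rho+O(\sigma e^{-\rho}),\qquad\gamma=\sigma^2\log\rho+c_\sigma+O(\sigma^2e^{-\rho}).$$
The derivatives of the error terms satisfy the same bounds.
\item[(ii)] Every point of $M_\sigma$ with $\rho\leq1$ is at distance $O(1)$ from $\{\rho=1\}$.
\item[(iii)] The period $T(\sigma)$ of $\tau$ is continuous in $\sigma$, and $T(\sigma)=O(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $P-\log\rho$ and its derivatives are $O(e^{-2\pi\rho})$ for $\rho\geq1$. This gives the estimate for $U$. On the segment $z=1/2$, $\rho\leq1$, we have $|\nabla U|=O(\sigma)$, so $\gamma=O(\sigma^2)$ there. Integrating \eqref{gamma} from the point $(1,1/2)$ gives the rest of (i).

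On $Q=\{\rho\leq1,\ |z|\leq1/2\}$ write $U=U_0+W$ and $\gamma=\gamma_0+\Gamma$. The function $W$ is harmonic on a neighbourhood of $Q$, and its $C^1$-norm on $Q$ is $O(\sigma)$. Moreover,
$$\rho|\nabla U_0|\leq\frac\rho2\int_\R\frac{d\zeta}{\rho^2+\zeta^2}=\frac\pi2.$$
By \eqref{gamma}, $|\nabla\Gamma|=O(\sigma)$ on $Q$. As $\Gamma(0,1/2)=0$, also $\Gamma=O(\sigma)$. So lengths of curves in the $(\rho,z)$-plane over $Q$ are uniformly comparable to their Schwarzschild lengths.

Given a point over $Q$, follow the radial Schwarzschild geodesic outwards until it reaches $\{\rho=1\}$ or $\{|z|=1/2\}$. Since $r\leq2$ on $Q$, this path has length $O(1)$. In the second case, continue along $|z|=1/2$, where $U$ and $\gamma$ are bounded. By periodicity this proves (ii).

On the interior of $J$ we have $\rho\,\partial_\rho U_0=1$, so \eqref{gamma} gives $\Gamma_z=2W_z$ there. Hence $\Gamma=2W-2W(0,\sigma/2)$ on $J$. The circle parametrized by $\tau$ closes up without a cone angle when its period is $2\pi\lim_{\rho\to0}\rho e^{\gamma-2U}$. Comparing with the Schwarzschild metric, we find
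\begin{equation}\label{period}
T(\sigma)=4\pi\sigma\,e^{-2W(0,\sigma/2)},
\end{equation}
and (iii) follows.
\end{proof}

The term $\sigma^2\log\rho$ in $\gamma$ is what produces the cone angle. Fix $\beta\in(0,1)$ and put
\begin{equation}\label{scale}
a=\beta^{-1/\sigma^2},\qquad g_\sigma=\beta^2a^{2\sigma-2}g,\qquad
t=\frac\rho a,\qquad w=\frac za,\qquad\theta=\beta a^{2\sigma-1}\tau.
\end{equation}

\begin{proposition}\label{model}
As $\sigma\to0$, the Ricci-flat manifolds $(M_\sigma,g_\sigma)$ have the following properties.
\begin{itemize}
\item[(i)] The period $\varepsilon(\sigma)$ of $\theta$ is positive, depends continuously on $\sigma$, and tends to zero.
\item[(ii)] The coefficients of $g_\sigma$ converge with all derivatives to those of the flat metric
\begin{equation}\label{flat}
dw^2+dt^2+\beta^2t^2d\varphi^2+d\theta^2.
\end{equation}
The convergence is uniform when $t$ is confined to a compact subset of $(0,\infty)$.
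\item[(iii)] Fix $\delta>0$. On $\{t\leq\delta\}$ we have $|\nabla w|\leq1+o(1)$, and every point of this set is within distance $\delta+o(1)$ of $\{t=\delta\}$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\varepsilon(\sigma)=\beta a^{2\sigma-1}T(\sigma)$, which gives (i). Since $a^{\sigma^2}=1/\beta$, Lemma \ref{estimates}(i) shows that, for $t\geq1/a$, the metric $g_\sigma$ is
\begin{equation}\label{kasner}
e^{2c_\sigma}t^{2\sigma^2-2\sigma}(dw^2+dt^2)+\beta^2t^{2-2\sigma}d\varphi^2+t^{2\sigma}d\theta^2,
\end{equation}
with each coefficient multiplied by a factor $1+O(\sigma e^{-at})$. The derivatives of order $j$ of these factors are $O(a^je^{-at})$. This proves (ii).

The function $w$ is harmonic and $g_\sigma$ is Ricci-flat. By Bochner's formula, $|\nabla w|^2$ is subharmonic. It is also $\Z$-invariant, and $\{t\leq\delta\}/\Z$ is compact. Its maximum is therefore attained on $\{t=\delta\}$, where (ii) applies.

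By Lemma \ref{estimates}(ii), a point with $t\leq1/a$ is at $g_\sigma$-distance $O(a^{\sigma-1})=o(1)$ from $\{t=1/a\}$. By \eqref{kasner}, a coordinate line from $t=1/a$ to $t=\delta$ has length at most
$$(1+o(1))\int_0^\delta t^{\sigma^2-\sigma}dt=\delta+o(1).$$
This completes the proof of (iii).
\end{proof}

Property (iii) says that the region near the chain is shallow and contains no short cuts. We record the resulting convergence criterion in a form which allows several chains.

Let $S$ be a line or a circle. Let $Y$ be a complete surface which is flat except at $m$ cone points, of angles less than $2\pi$. Denote by $t$ the distance in $X=S\times Y$ to the singular set, and by $w$ the projection onto $S$. Given a map into $X$, we use the same letters for the pull-backs of these functions.

\begin{lemma}\label{GH}
Let $N_i$ be Riemannian manifolds with continuous surjections $f_i:N_i\to X$ for which $w$ is smooth. Suppose that, for every small $\delta>0$, the following hold as $i\to\infty$.
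\begin{itemize}
\item[(i)] Over $\{\delta\leq t\leq1/\delta\}$, the map $f_i$ is a trivial circle bundle. Its metric is $(1+o(1))$-bi-Lipschitz to the product of the base with a circle of length $o(1)$.
\item[(ii)] The conclusion of Proposition \ref{model}(iii) holds in $N_i$.
\end{itemize}
Then $N_i$, with base points over a fixed point of $X$, converges to $X$.
\end{lemma}

\begin{proof}
The set $\{t\leq\delta\}\subset X$ consists of $m$ tubes. Let $c$ be a curve in $N_i$, from $x$ to $y$, which stays in $\{t\leq1/\delta\}$. Along $c$ we have $|\nabla w|\leq1+o(1)$.

Consider the arc of $c$ from its first point over a tube to its last point over the same tube. The images of the ends of this arc have $Y$-components at most $2\delta$ apart. So their distance in $X$ is at most $2\delta$ plus $1+o(1)$ times the length of the arc. We repeat this with the rest of $c$, using each tube at most once. Outside the arcs so obtained, (i) applies. Hence
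$$d_X(f_i(x),f_i(y))\leq(1+o(1))\operatorname{length}(c)+2m\delta.$$
In particular, if $\delta$ is small, curves of bounded length starting over a given bounded set cannot reach $\{t=1/\delta\}$. Over bounded sets we therefore have
\begin{equation}\label{lower}
d_X(f_i(x),f_i(y))\leq d_{N_i}(x,y)+2m\delta+o(1).
\end{equation}

For the opposite inequality, use (ii) to move $x$ and $y$ into $\{t\geq\delta\}$. By \eqref{lower}, this moves their images by $O(\delta)$. Join the new images by a shortest path in $X$. Where its $Y$-component crosses one of the discs of radius $\delta$, divert it along the boundary circle. This adds $O(\delta)$ to the length. Lifting the path and applying (i), we get
$$d_{N_i}(x,y)\leq d_X(f_i(x),f_i(y))+O(\delta)+o(1).$$
Since $\delta$ is arbitrary, the $f_i$ are pointed Gromov--Hausdorff approximations.
\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{1}]
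Suppose that the $M_i$ are orientable, and take the slices $F_i$ of Proposition \ref{F}. Choose $y_i\in F_i\cap B(p_i,1)$ and put $r_i=1$. By Proposition \ref{uniform}, the hypothesis \eqref{hyp} is satisfied. Lemma \ref{improve} shows that $\R^{n-2}\times Y$ belongs to $\F$. In particular it has no boundary, so $Y$ is neither a half-line nor an interval. Part (i) now follows from Lemma \ref{list}.

For (ii), we may assume that no $M_i$ is orientable. By Lemma \ref{split}(i) and a diagonal argument, there are maps $w_i$ on $M_i$ which converge to the projection onto $\R^{n-2}$ and whose splitting error on every fixed ball tends to zero. Their lifts to the orientation covers have the latter property too, since a ball in the cover maps onto the corresponding ball with multiplicity at most two.

By Lemma \ref{split}(ii) and part (i), a subsequence of the covers converges to some $\R^{n-2}\times\R^2/H$, and the lifts converge to the first projection. The deck involutions subconverge to an isometry of order at most two which preserves this projection. It therefore acts on the second factor only, and $Y$ is the quotient of that factor.
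\end{proof}

\begin{proof}[Proof of Corollary \ref{2}]
A tangent cone of $X$ is a limit of the given manifolds rescaled by factors tending to infinity. It is thus an almost Ricci-flat limit of orientable $n$-manifolds, and Theorem \ref{1}(i) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{3}]
If the limit $X$ is not a point, we may normalize the diameters to be $1$. Let $\hat M_i\to M_i$ be a normal covering with group $\Z^{n-2}$. Along a subsequence, $\hat M_i$ converges equivariantly to a space $\hat X$ with a closed abelian group $G$ of isometries, and $\hat X/G=X$. Since $X$ is compact, the splitting theorem \cite{CC1} gives $\hat X=\R^d\times K$ with $K$ compact.

By a lemma of Gromov (see \cite[Chapter 7]{Pe}), the deck group contains $n-2$ independent elements which move the base point by at most $2$, and which generate a subgroup whose nontrivial elements all move it by at least $1$. In the limit we obtain $1$-separated subsets of $\hat X$ with at least $R^{n-2}$ points and diameter $O(R)$, for every $R$. Hence $d\geq n-2$.

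By Theorem \ref{1}(i), $K$ is a flat torus or a point. The displacement function of an element of $G$ is $G$-invariant, and so it is bounded. Therefore $G$ acts on $\R^d$ by translations. It follows that a subgroup of finite index in $G$ acts by translations on $\R^d\times K$. The quotient by this subgroup is a flat torus, and $X$ is a finite quotient of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{4}]
The functions $(w,t,\varphi)$ of \eqref{scale} define a continuous surjection $M_\sigma\to\R\times C_\beta$. By Proposition \ref{model} and Lemma \ref{GH}, the manifolds $(M_\sigma,g_\sigma)$ converge to $\R\times C_\beta$ as $\sigma\to0$. For $n>4$ we multiply by $\R^{n-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5}]
We glue chains into a thin flat circle bundle, much as Anderson \cite{An2} glues in single Schwarzschild metrics. Suppose first that $Y$ is the boundary of a convex polyhedron, with vertices $q_1,\dots,q_m$ and cone angles $2\pi\beta_j<2\pi$. Let $S$ be $\R$ or $\R/\Z$. Choose $\delta_0$ so that the discs $B(q_j,4\delta_0)$ are disjoint and isometric to discs in the cones $C_{\beta_j}$.

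Let $\varepsilon>0$ be small. By Proposition \ref{model}(i), for each $j$ there is $\sigma_j$ such that the coordinate $\theta$ of \eqref{scale}, formed with $\beta=\beta_j$, has period exactly $\varepsilon$. We can arrange that $\sigma_j\to0$ as $\varepsilon\to0$. Let $a_j$ be the corresponding value of $a$.

If $S=\R$, let $Z_j=M_{\sigma_j}$. If $S=\R/\Z$, let $Z_j$ be the quotient of $M_{\sigma_j}$ by $z\mapsto z+\lfloor a_j\rfloor$, and redefine $w$ as $z/\lfloor a_j\rfloor\in\R/\Z$. As $\lfloor a_j\rfloor/a_j\to1$, Proposition \ref{model} remains valid.

Form a $4$-manifold $N_\varepsilon$ from the flat manifold
$$S\times\Bigl(Y-\bigcup_j\bar B(q_j,\delta_0)\Bigr)\times\R/\varepsilon\Z$$
and the sets $\{t<3\delta_0\}\subset Z_j$, by identifying the regions $\delta_0<t<3\delta_0$ through the coordinates $(w,t,\varphi,\theta)$. On each of these regions, interpolate between $g_{\sigma_j}$ and the flat metric \eqref{flat} with a fixed cut-off function of $t$.

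The resulting metric is complete, and it is Ricci-flat outside the gluing regions. On them its curvature tends uniformly to zero as $\varepsilon\to0$, by Proposition \ref{model}(ii). The manifold $N_\varepsilon$ is orientable, since it is so outside a subset of codimension two. By Lemma \ref{GH}, it converges to $S\times Y$. If $S=\R/\Z$, then $N_\varepsilon$ is closed. In that case $w:N_\varepsilon\to S$ has a section, so $b_1(N_\varepsilon)\geq1$.

A general convex surface is a Gromov--Hausdorff limit of boundaries of convex polyhedra \cite[\S10.2]{BBI}, and a diagonal argument gives the same conclusion for it. For $n>4$ we multiply by $S^{n-4}=S\times\dots\times S$. In the closed case the manifolds have $b_1\geq n-3$. To obtain equality, we bound $b_1(N_\varepsilon)$ from above. The complement of $\{t=0\}$ in $N_\varepsilon$ is
$$S\times(Y-\{q_1,\dots,q_m\})\times\R/\varepsilon\Z,$$
and its fundamental group surjects onto $\pi_1(N_\varepsilon)$. In each $Z_j$ both the $\varphi$-circle and the $\theta$-circle shrink to a point. Since $Y$ is a sphere, $\pi_1(N_\varepsilon)$ is generated by the circle $S$. Thus $b_1(N_\varepsilon)=1$.
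\end{proof}

\end{document}
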